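\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\red}{\mathrm{red}}
\begin{document}
\title[An integral formula and the CR positive mass theorem]{An integral formula on K\"ahler fillings and the CR positive mass theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Reilly type formula for the total Webster curvature of the boundary of a K\"ahler manifold. It gives a sharp upper bound for the CR Yamabe constant in terms of intersection numbers on a filling. From this bound we deduce the CR positive mass theorem in every dimension, for fillable CR structures that are spherical near the blow-up point and arbitrary elsewhere. No spin condition is needed. It follows that in dimension at least five the CR Yamabe constant is always attained, and that only the sphere has the largest value.
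\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a compact K\"ahler manifold of complex dimension $n+1\geq2$ with boundary $\Sigma$. For a real function $F$ vanishing on $\Sigma$, the K\"ahler version of Reilly's formula \cite{R} found by X. Wang \cite{W} reads
\[
\int_\Omega|\square F|^2-|D^{1,1}F|^2=\frac14\int_\Sigma H_b\Big(\frac{\partial F}{\partial\nu}\Big)^2,
\]
where $H_b$ is the trace of the Levi form. The curvature of $\Omega$ is absent. By solving one Dirichlet problem, Wang obtained a sharp inequality for $H_b$ in an arbitrary K\"ahler manifold, with equality when $F$ is a K\"ahler potential.

We apply this scheme to the Webster scalar curvature. The solution of the Dirichlet problem will be the K\"ahler potential itself, and it may have logarithmic poles. Suppose that
\[
i\partial\bar\partial\varphi=\omega+2\pi[E],\qquad\varphi|_\Sigma=0,
\]
where $\omega$ is the K\"ahler form and $E$ is an effective divisor in the interior of $\Omega$. Let $R$ and $d\mu$ be the Webster curvature and volume form of the contact form induced by $\varphi$. Put
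\[
\kappa(E)=(K_\Omega+E_\red)\cdot(-E)^n,\qquad\vol(E)=E\cdot(-E)^n.
\]
We show that
\[
\begin{split}
\frac1n\int_\Sigma R\,d\mu+\frac1{n+1}\int_\Omega Q\,\omega^{n+1}\leq{}&(2\pi)^{n+1}\kappa(E)+(n+1)\int_\Sigma\frac{d\mu}{|\partial\varphi|^2}\\
&+\frac1{n+1}\int_\Omega\langle B,\Ric\rangle\,\omega^{n+1},
\end{split}
\]
where $Q\geq0$ and $B$ is a Hermitian tensor with $0\leq B\leq I$. A Ricci term is present, but we are free to choose the metric. A Monge--Amp\`ere equation makes the last two terms harmless, so the outcome, as in \cite{W}, carries no curvature hypothesis.

Our first application concerns the CR Yamabe constant
\[
\Y(\Sigma)=\inf_\theta\frac{\int_\Sigma R_\theta\,\theta\wedge(d\theta)^n}{\big(\int_\Sigma\theta\wedge(d\theta)^n\big)^{n/(n+1)}}.
\]
In our normalization $\Y(\mathbb S^{2n+1})=2\pi n(n+1)$, by \cite{JL2}. Call a nonzero effective divisor $E$ in the interior of $\Omega$ \emph{admissible} if its support contains all compact irreducible analytic sets of positive dimension, and $\mathcal O(-E)$ has a metric of positive curvature near this support.

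\bigskip\noindent{\bf Theorem A.} {\em Let $\Omega$ be a compact connected complex manifold of dimension $n+1\geq2$ with strictly pseudoconvex boundary $\Sigma$. For every admissible divisor $E$,
\[
\Y(\Sigma)\leq2\pi n\,\frac{\kappa(E)}{\vol(E)^{n/(n+1)}}.
\]}

Equality holds for the ball blown up at a point.

From now on CR manifolds are compact, connected and strictly pseudoconvex, of dimension $2n+1$. A \emph{Stein filling} of $\Sigma$ is a compact normal complex space with Stein interior which, near its boundary, is a complex manifold with smooth boundary $\Sigma$. It exists when $\Sigma$ is embeddable \cite{HL}, and hence always when $n\geq2$ \cite{BdM}. Theorem A restricts its singularities.

\bigskip\noindent{\bf Theorem B.} {\em Let $X$ be a Stein filling of $\Sigma$.
\begin{enumerate}
\item If $x\in X$ is log terminal with normalized volume $\widehat{\vol}(x)$, then $\Y(\Sigma)\leq2\pi n\,\widehat{\vol}(x)^{1/(n+1)}$. For a quotient singularity $\mathbb C^{n+1}/\Gamma$ this bound is $|\Gamma|^{-1/(n+1)}\Y(\mathbb S^{2n+1})$.
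\item If $n=1$ and $\Y(\Sigma)>0$, then $X$ has only quotient singularities. If $\Y(\Sigma)>\Y(\mathbb S^3)/\sqrt2$, then $X$ is smooth.
\end{enumerate}}

The main application is to the positive mass problem. Suppose that $\Y(\Sigma)>0$ and that $\Sigma$ is spherical near a point $q$. In Heisenberg coordinates centered at $q$, with gauge $\rho$, the Green function of the CR Yamabe operator has the form
\[
G=\rho^{-2n}+\m+O(\rho).
\]
The number $\m$ is the mass. Up to a positive factor it is the $p$-mass of the asymptotically flat pseudohermitian manifold obtained by blowing up $\Sigma$ at $q$.

\bigskip\noindent{\bf Theorem C.} {\em Suppose that $\Y(\Sigma)>0$ and that $\Sigma$ is spherical near $q$. If $n=1$, suppose also that $\Sigma$ has a Stein filling. Then $\m\geq0$, and $\m=0$ if and only if $\Sigma$ is CR equivalent to $\mathbb S^{2n+1}$.}

\bigskip
In Riemannian geometry the corresponding statement follows from the positive mass theorem \cite{SY}, and Schoen used it to finish the Yamabe problem \cite{S1}. The CR case is known in dimension three. Cheng, Malchiodi and Yang \cite{CMY1} proved positivity of the mass at every point when the CR Paneitz operator is nonnegative, and Takeuchi \cite{T} showed that embeddability implies this condition. In higher dimensions, the results we know of require $\Sigma$ to be spherical \emph{everywhere}. Cheng, Chiu and Yang \cite{CCY} treated such manifolds for $n\geq3$, and for $n=2$ under an extra integrability condition. Cheng and Chiu \cite{CC} treated $n=2$ under a spin condition. Theorem C removes these hypotheses. We do keep the hypothesis that the structure is spherical near $q$; ends that are only asymptotic to the Heisenberg CR structure are not considered here.

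Jerison and Lee \cite{JL1} proved that $\Y(\Sigma)\leq\Y(\mathbb S^{2n+1})$, and that the infimum is attained if the inequality is strict. They proved strictness for $n\geq2$ when $\Sigma$ is not spherical \cite{JL3}. After \cite{CCY,CC}, the remaining case with $n\geq2$ was that of general spherical five-manifolds, where constant curvature contact forms were known to exist \cite{GY} but not known to minimize. We obtain the full statement.

\bigskip\noindent{\bf Theorem D.} {\em Let $n\geq2$. Then $\Y(\Sigma)<\Y(\mathbb S^{2n+1})$ unless $\Sigma$ is CR equivalent to the sphere. In particular $\Y(\Sigma)$ is always attained.}

\bigskip
For $n=1$ this fails on non-embeddable Rossi spheres \cite{CMY2}.

Several ideas in the proofs have earlier sources. Fillings by solutions of a Monge--Amp\`ere Dirichlet problem were studied in \cite{GKY}. Our differential inequality is a nondegenerate relative of the curvature property of Monge--Amp\`ere foliations in \cite{BeBu}, and of the convexity of the K-energy along geodesics \cite{Ch,BB}. For circle bundles, Lahdili, Legendre and Scarpa \cite{LLS} related the total Webster curvature to invariants of test configurations. The reduction of a mass inequality to an obstruction on a closed manifold is due to Lohkamp \cite{Lo}, and the treatment of zero mass by deformation follows \cite{SY}.

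Section 2 contains the integral formula. Theorem A is proved in Section 3 and Theorem B in Section 4. In Section 5 we study connected sums with a Heisenberg nilmanifold, and in Section 6 we prove Theorems C and D.

\section{An integral formula on a K\"ahler filling}

We write $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. Repeated indices are summed, and Greek indices run from $1$ to $n$.

Let $\theta$ be a contact form with positive Levi form, $T$ its Reeb field and $d\mu=\theta\wedge(d\theta)^n$. Take a frame $Z_\alpha$ of $T^{1,0}\Sigma$ whose dual forms satisfy $\theta^\alpha(T)=0$ and $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$. The Tanaka--Webster connection forms $\eta_\alpha{}^\beta$ are skew-Hermitian, and
\begin{equation}\label{str}
d\theta^\beta=\theta^\alpha\wedge\eta_\alpha{}^\beta+A_{\bar\alpha\bar\beta}\,\theta\wedge\theta^{\bar\alpha},
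\end{equation}
where $A$ is the torsion. The local $1$-form $\eta=i\eta_\alpha{}^\alpha$ is real, and the Webster scalar curvature is given by
\begin{equation}\label{R}
R\,d\mu=n\,\theta\wedge d\eta\wedge(d\theta)^{n-1};
\end{equation}
see \cite{Le}.

Let $\Omega$ be a compact connected complex manifold with nonempty smooth boundary $\Sigma$, and let $\omega$ be a K\"ahler form, smooth up to $\Sigma$. We write $\square f=\operatorname{tr}_\omega dd^cf$, and $\Ric$ for the Ricci form. Let $E=\sum a_jE_j$ be an effective divisor with compact support in the interior, and $E_\red=\sum E_j$. Suppose that $\varphi$ is smooth off $E$ up to the boundary, and that
\begin{equation}\label{pot}
dd^c\varphi=\omega+2\pi[E],\qquad\varphi|_\Sigma=0.
\end{equation}
Locally $\varphi$ is the sum of a smooth function and $\sum a_j\log|s_j|^2$, where $s_j$ defines $E_j$. By the maximum principle and Hopf's lemma, $\varphi<0$ inside and $d\varphi\neq0$ on $\Sigma$. Hence $\theta=d^c\varphi|_\Sigma$ is a contact form, and
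\[
P=|\partial\varphi|^2-\varphi
\]
is positive on $\Omega\setminus E$.

The following expression for the Webster curvature is due to Li and Luk \cite{LL}. We include a proof to fix the constants.

\begin{lemma}\label{bdry}
On $\Sigma$,
\[
\frac1nR\,d\mu=\theta\wedge(\Ric-dd^c\log P)\wedge\omega^{n-1}+\frac{n+1}{|\partial\varphi|^2}\,d\mu.
\]
\end{lemma}

\begin{proof}
Near a point of $\Sigma$ let $Z_\alpha$ be a unitary frame of $\ker\partial\varphi$. Let $\xi$ be the $(1,0)$-field orthogonal to it with $\xi\varphi=1$, and put $r=|\xi|^2=|\partial\varphi|^{-2}$. In the dual coframe $\partial\varphi,\theta^\alpha$ we have
\begin{equation}\label{levi}
\partial\bar\partial\varphi=\theta^\alpha\wedge\theta^{\bar\alpha}+r\,\partial\varphi\wedge\bar\partial\varphi.
\end{equation}
On $\Sigma$ we have $\partial\varphi=i\theta$ and $T=i(\xi-\bar\xi)$. Choose holomorphic coordinates and put $k=\log\big(|\partial\varphi|^2\det(\varphi_{j\bar l})\big)$. After multiplying $Z_1$ by a function of modulus one,
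\[
\partial\varphi\wedge\theta^1\wedge\dots\wedge\theta^n=e^{k/2}dz^0\wedge\dots\wedge dz^n.
\]
Differentiating this identity gives, for every $(0,1)$-vector $\bar V$,
\[
d\theta^\alpha(\bar V,Z_\alpha)=\tfrac12\bar Vk-r\,\bar V\varphi.
\]
Next differentiate (\ref{levi}) and evaluate on $(\xi,Z_\alpha,Z_{\bar\alpha})$. This gives
\[
d\theta^\alpha(\xi,Z_\alpha)=nr-d\theta^{\bar\alpha}(\xi,Z_{\bar\alpha})=(n+1)r-\tfrac12\xi k.
\]
By (\ref{str}) we obtain
\[
\eta(Z_{\bar\beta})=-\tfrac i2Z_{\bar\beta}k,\qquad\eta(T)=(n+2)r-\tfrac12(\xi+\bar\xi)k.
\]
Since $\eta$ is real, $\eta=-d^ck+(n+2)r\theta$. On $\Sigma$ we also have $d^c\log P=d^c\log|\partial\varphi|^2-r\theta$. Therefore
\[
\eta=-d^c\log\det(\varphi_{j\bar l})-d^c\log P+(n+1)r\theta,
\]
and the lemma follows from (\ref{R}).
\end{proof}

Denote covariant derivatives in a unitary frame by subscripts, and put
\[
Q=\frac{\varphi_{jk}\varphi_{\bar j\bar k}}P-\frac{|\partial P|^2}{P^2},\qquad B_{j\bar k}=\delta_{jk}-\frac{\varphi_j\varphi_{\bar k}}P,\qquad\langle B,\Ric\rangle=B_{k\bar j}R_{j\bar k}.
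\]

\begin{lemma}\label{boch}
On $\Omega\setminus E$ we have $Q\geq0$, $0\leq B\leq I$ and
\[
\square\log P=Q+\operatorname{tr}_\omega\Ric-\langle B,\Ric\rangle.
\]
\end{lemma}

\begin{proof}
Since $\varphi_{j\bar k}=\delta_{jk}$, the Ricci identity gives $\varphi_{jk\bar k}=R_{j\bar l}\varphi_l$. Thus
\[
P_k=\varphi_{jk}\varphi_{\bar j},\qquad\square P=\varphi_{jk}\varphi_{\bar j\bar k}+R_{j\bar l}\varphi_{\bar j}\varphi_l.
\]
This proves the identity. The inequalities follow from $|\partial\varphi|^2\leq P$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{theorem}\label{formula}
Under the assumption (\ref{pot}),
\begin{equation}\label{id}
\begin{split}
\frac1n\int_\Sigma R\,d\mu+\frac1{n+1}\int_\Omega Q\,\omega^{n+1}\leq{}&(2\pi)^{n+1}\kappa(E)+(n+1)\int_\Sigma\frac{d\mu}{|\partial\varphi|^2}\\
&+\frac1{n+1}\int_\Omega\langle B,\Ric\rangle\,\omega^{n+1},
\end{split}
\end{equation}
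with equality if $E=0$. Moreover,
\begin{equation}\label{vol}
\int_\Sigma d\mu=(2\pi)^{n+1}\vol(E)+\int_\Omega\omega^{n+1}.
\end{equation}
\end{theorem}

\begin{proof}
The cohomology classes of $\omega$ and $\Ric$ are $-2\pi E$ and $-2\pi K_\Omega$. Stokes' theorem and (\ref{pot}) therefore give (\ref{vol}) and
\begin{equation}\label{one}
\int_\Sigma\theta\wedge\Ric\wedge\omega^{n-1}=\int_\Omega\Ric\wedge\omega^n+(2\pi)^{n+1}K_\Omega\cdot(-E)^n.
\end{equation}
Stokes' theorem on $\Sigma$ gives
\begin{equation}\label{two}
\int_\Sigma\theta\wedge dd^c\log P\wedge\omega^{n-1}=\int_\Sigma d^c\log P\wedge\omega^n.
\end{equation}

To estimate this flux, let $s$ be the canonical section of $\mathcal O(E_\red)$. Choose a metric with $|s|=1$ near $\Sigma$, and write $dd^c\log|s|^2=2\pi[E_\red]-\Theta$. The local form of $\varphi$ shows that $|s|^2P$ is bounded. So $w=\log P+\log|s|^2$ is bounded above, and Lemma \ref{boch} shows that $\square w\geq-C$ off $E$. An analytic set is removable for subharmonic functions that are bounded above. Hence $w$ extends across $E$, and $dd^cw\wedge\omega^n$ is a measure whose restriction to $E$ is nonnegative. Since $\int_\Omega\Theta\wedge\omega^n=2\pi\int_{E_\red}\omega^n$, we get
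\begin{align*}
\int_\Sigma d^c\log P\wedge\omega^n&=\int_\Omega dd^cw\wedge\omega^n\\
&\geq\frac1{n+1}\int_{\Omega\setminus E}\square\log P\;\omega^{n+1}-(2\pi)^{n+1}E_\red\cdot(-E)^n.
\end{align*}
Now integrate Lemma \ref{bdry} and insert (\ref{one}), (\ref{two}) and Lemma \ref{boch}. The two integrals of $\Ric\wedge\omega^n$ cancel, and (\ref{id}) remains.
\end{proof}

\section{An upper bound for the CR Yamabe constant}

In this section $\Omega$ and $E$ are as in Theorem A.

\begin{lemma}\label{init}
There are a K\"ahler form $\omega_0$ and a function $\varphi_0$ satisfying (\ref{pot}).
\end{lemma}

\begin{proof}
By Grauert's theorem \cite{Gr}, the interior of $\Omega$ maps properly onto a Stein space, biholomorphically outside $E$. So for any compact subset of the interior there is a function $\psi=\sum|F_j|^2$, with $F_j$ holomorphic, that is strictly plurisubharmonic at the points of this subset outside $E$.

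Take a defining function of $\Sigma$ that is strictly plurisubharmonic on a collar. Compose it with a convex function so that it becomes constant further inside. Then add a small multiple of $\psi$, cut off in the region where the composition is strictly plurisubharmonic. The result is a plurisubharmonic defining function $\tau$ that is strictly plurisubharmonic outside $E$.

Give $\mathcal O(E)$ a metric with negative curvature near $E$ such that its canonical section $s_E$ has length one near $\Sigma$. Then $\varphi_0=\log|s_E|^2+C\tau$ works for large $C$.
\end{proof}

We use the following theorem of Guan and Li \cite{GL}. If $f$ is smooth on $\Omega$ and $0<f\leq1$, so that $0$ is a subsolution, then the problem
\[
(\omega_0+dd^cv)^{n+1}=f\,\omega_0^{n+1},\qquad v|_\Sigma=0
\]
has a solution, smooth up to $\Sigma$, with $\omega_0+dd^cv>0$.

\begin{proof}[Proof of Theorem A]
Choose $b>0$ with $\Ric(\omega_0)\leq b\,\omega_0$. Fix a smooth convex function $\lambda$ with $\lambda=0$ on $(-\infty,-1]$ and $\lambda'=1$ on $[0,\infty)$. Fix $t>0$. For small $\epsilon>0$ the smooth function $f=\epsilon\,e^{b\lambda(\varphi_0+t)}$ is less than $1$. Let $v$ be the corresponding solution, and put
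\[
\omega=\omega_0+dd^cv,\qquad\varphi=\varphi_0+v.
\]
These satisfy (\ref{pot}). At an interior minimum of $v$ we would have $\omega\geq\omega_0$, which contradicts $f<1$. Hence $v\geq0$.

We first estimate the Ricci term in (\ref{id}). Off $E$,
\[
\Ric(\omega)=\Ric(\omega_0)-b\,dd^c\lambda(\varphi_0+t)\leq b\big(1-\lambda'(\varphi_0+t)\big)\omega_0\leq\frac bt(-\varphi_0)\,\omega_0.
\]
Put $I_k=\int_\Omega(-\varphi_0)\,\omega_0^k\wedge\omega^{n+1-k}$. Since $0\leq B\leq I$,
\[
\frac1{n+1}\int_\Omega\langle B,\Ric\rangle\,\omega^{n+1}\leq\frac bt\,I_1.
\]
Both $\varphi_0$ and $v$ vanish on $\Sigma$, so for $1\leq k\leq n$
\begin{align*}
I_k-I_{k+1}&=\int_\Omega(-\varphi_0)\,dd^cv\wedge\omega_0^k\wedge\omega^{n-k}\\
&=-\int_\Omega v\,(\omega_0+2\pi[E])\wedge\omega_0^k\wedge\omega^{n-k}\leq0.
\end{align*}
Thus $I_1\leq I_{n+1}$, and $I_{n+1}$ is a finite number independent of $t$ and $\epsilon$.

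We next estimate the boundary term. Let $\square_0$ be the Laplacian of $\omega_0$, and solve $\square_0h=-(n+1)$ with $h|_\Sigma=0$. Since $\square_0v>-(n+1)$, we have $\varphi\leq\varphi_0+h$. The function $\varphi_0+h$ is harmonic off $E$, vanishes on $\Sigma$ and tends to $-\infty$ along $E$. By Hopf's lemma its outward normal derivative is positive. Hence $d\varphi=\chi\,d\varphi_0$ along $\Sigma$ with $c\leq\chi\leq1$, where $c>0$ does not depend on $\epsilon$. At points of $\Sigma$,
\begin{align*}
|\partial\varphi|_\omega^2\,\omega^{n+1}&=(n+1)\,d\varphi\wedge d^c\varphi\wedge\omega^n\\
&=\chi^{n+2}\,|\partial\varphi_0|_{\omega_0}^2\,\omega_0^{n+1}.
\end{align*}
Therefore $|\partial\varphi|_\omega^{-2}=O(\epsilon)$ on $\Sigma$, for fixed $t$.

By (\ref{vol}), $\int_\Sigma d\mu$ tends to $(2\pi)^{n+1}\vol(E)>0$ as $\epsilon\to0$. The definition of $\Y(\Sigma)$ and (\ref{id}) now give
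\[
\frac1n\,\Y(\Sigma)\,(2\pi)^n\vol(E)^{n/(n+1)}\leq(2\pi)^{n+1}\kappa(E)+\frac bt\,I_{n+1}.
\]
Let $t\to\infty$.
\end{proof}

\begin{remark}
The bound is unchanged when $E$ is multiplied by a constant, so it also holds for rational divisors. For the exceptional divisor of a blown-up smooth point, $\kappa(E)=n+1$ and $\vol(E)=1$.
\end{remark}

\section{Singularities of the Stein filling}

We use Hironaka's theorem in the following form. A normal space $X'$ as below has a resolution $\nu:\Omega\to X'$, biholomorphic over the regular part, with an effective divisor $F$ whose support is the exceptional set and such that $-F$ is relatively ample. A relatively ample line bundle over a Stein space has a metric of positive curvature near each fiber.

\begin{proof}[Proof of Theorem B]
(1) An isolated singularity is algebraic, so we may use the results of Li and Xu \cite{LX}. A Koll\'ar component over $x$ is a prime divisor $S$ on a normal modification $X'\to X$, biholomorphic outside $x$, such that $S$ is the fiber over $x$, the pair $(X',S)$ is purely log terminal, and $-S$ is $\mathbb Q$-Cartier and relatively ample. If $a(S)$ is its log discrepancy, then $K_{X'}+S$ is numerically equivalent to $a(S)S$ along $S$. By \cite{LX},
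\[
\widehat{\vol}(x)=\inf_S\;a(S)^{n+1}\,S\cdot(-S)^n,
\]
and this number is $(n+1)^{n+1}/|\Gamma|$ for an isolated quotient singularity with $\Gamma$ acting freely off the origin.

Resolve $X'$ as above. For large $k$, the rational divisor $E_k=k\nu^*S+F$ is admissible, and its support does not depend on $k$. By the projection formula, as $k\to\infty$,
\[
k^{-n}\kappa(E_k)\to(K_{X'}+S)\cdot(-S)^n=a(S)\,S\cdot(-S)^n,
\]
and $k^{-n-1}\vol(E_k)\to S\cdot(-S)^n$. Apply Theorem A and take the infimum over $S$.

(2) Assume that $X$ is singular. Take a resolution whose exceptional curves $E_j$ have simple normal crossings. Their intersection matrix is negative definite. So there are unique rational numbers $c_j$ such that $K_\Omega+\sum E_j$ and $\sum c_jE_j$ have the same degree on each exceptional curve.

For any positive rational numbers $b_j$, the exceptional divisor $E$ determined by $-E\cdot E_j=b_j$ has positive coefficients and is admissible \cite{Gr}. It satisfies $\kappa(E)=\sum c_jb_j$. If $c_1\leq0$, let $(b_j)$ tend to $(1,0,\dots,0)$. Then $\vol(E)$ has a positive limit, and Theorem A gives $\Y(\Sigma)\leq0$.

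So $\Y(\Sigma)>0$ forces all $c_j>0$. Surface singularities with this property are log terminal, and hence are quotient singularities \cite[Chapter 4]{KM}. The last assertion follows from (1), since $|\Gamma|\geq2$ at a singular point.
\end{proof}

\begin{remark}
The bound in (1) is attained by $\mathbb S^{2n+1}/\Gamma$, as one sees by lifting contact forms to the sphere.
\end{remark}

\section{Connected sums with a Heisenberg nilmanifold}

Let $\mathcal U=\{(z,w)\in\mathbb C^n\times\mathbb C:\Ima w\geq|z|^2\}$. Its boundary is the Heisenberg group $\mathbb H^n$. We put
\[
\sigma=|z|^2-\Ima w,\qquad\theta_0=d^c\sigma|_{\mathbb H^n},\qquad\rho=|w|^{1/2}.
\]
The form $\theta_0$ has zero curvature and torsion. The dilations $(z,w)\mapsto(az,a^2w)$, $a>0$, multiply it by constants. The inversion $(z,w)\mapsto(z/w,-1/w)$ preserves $\mathcal U\setminus\{0\}$, replaces $\rho$ by $1/\rho$ and pulls $\theta_0$ back to $\rho^{-4}\theta_0$.

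Let $\Lambda$ be the group of the transformations
\[
(z,w)\mapsto(z+a,\;w+s+2i\,z\cdot\bar a+i|a|^2),\qquad a\in\mathbb Z[i]^n,\quad s\in2\mathbb Z.
\]
It preserves $\sigma$ and $\theta_0$. Using $e^{\pi iw}$ as a fiber coordinate, we identify $\mathcal U/\Lambda$ with the complement of the zero section $D$ in a closed disc bundle $N$. This is the unit disc bundle of a negative line bundle over the torus $\mathbb C^n/\mathbb Z[i]^n$, with squared norm $\Psi=e^{2\pi\sigma}$. The function $\Psi$ is plurisubharmonic on $N$, strictly so off $D$, and $0\leq\Psi\leq1$. Fix $\rho_*>0$ such that $\{\rho\leq\rho_*\}\subset\mathcal U$ embeds in $N$.

Now let $X$ be a Stein filling of $\Sigma$, and let $\Sigma$ be spherical near $q$. Take a CR chart that sends $q$ to $0\in\mathbb H^n$. By Lewy's extension theorem it extends to a biholomorphism, smooth up to the boundary, from a neighborhood of $q$ in $X$ to a neighborhood of $0$ in $\mathcal U$. After inversion, a punctured neighborhood of $q$ in $X$ becomes the \emph{end} $\{\rho>\rho_0\}\subset\mathcal U$. A dilation makes $\rho_0$ as small as we wish.

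For $\rho_0<\epsilon<\rho_*/6$, glue
\[
X\setminus\big(\{q\}\cup\{\rho\geq3\epsilon\}\big)\qquad\text{and}\qquad N\setminus\{\rho\leq\epsilon\}
\]
along $\{\epsilon<\rho<3\epsilon\}$. We obtain a compact normal space $X_\epsilon$ with smooth strictly pseudoconvex boundary $\Sigma_\epsilon=\Sigma\,\#\,(\mathbb H^n/\Lambda)$.

\begin{proposition}\label{nil}
There is $\epsilon_n>0$, depending only on $n$, such that $\Y(\Sigma_\epsilon)\leq0$ whenever $\rho_0<\epsilon<\epsilon_n$.
\end{proposition}

\begin{proof}
We first show that every compact irreducible analytic set $C$ of positive dimension in the interior of $X_\epsilon$ lies in $D$. The function $g=\operatorname{Re}(-iw)^{-1/2}$ is pluriharmonic on $\mathcal U\setminus\{0\}$, and
\[
\frac1{\sqrt2\,\rho}\leq g\leq\frac1\rho.
\]
Let $\zeta$ be a cutoff supported in $\{\rho<\rho_*\}$ and equal to $1$ on $\{\rho\leq\rho_*/2\}$. Fix $\delta>0$ so small that $\Phi=\Psi-\delta\zeta g$ is strictly plurisubharmonic on $N\setminus(D\cup\{0\})$. For small $\epsilon$ there is a number $c$ with
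\[
\max_{\rho=\epsilon}\Phi\leq1-\frac\delta{\sqrt2\,\epsilon}<c<-\frac\delta{2\epsilon}\leq\min_{\rho=2\epsilon}\Phi.
\]
Define a function on $X_\epsilon$ to be $\Phi$ on $N\setminus\{\rho<2\epsilon\}$, to be $\max(\Phi,c)$ on $\{\epsilon\leq\rho\leq2\epsilon\}$, and to be $c$ on the remaining part, which comes from $X$. It is plurisubharmonic, hence constant on $C$. So $C$ avoids $N\setminus(D\cup\{\rho\leq2\epsilon\})$, where the function is strictly plurisubharmonic. The interior of $X$ is Stein and cannot contain $C$. Thus $C\subset D$.

Resolve the singular points of $X_\epsilon$ as in Section 4, with exceptional divisor $F$, which may be zero. It is disjoint from $D$, and $E_k=kD+F$ is admissible for every $k\geq1$. By adjunction, $(K+D)|_D=K_D$ is trivial. Hence $\kappa(E_k)=\kappa(F)$, while $\vol(E_k)\to\infty$. Theorem A gives $\Y(\Sigma_\epsilon)\leq0$.
\end{proof}

\section{The positive mass theorem and the CR Yamabe problem}

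The CR Yamabe operator is $L=-(2+\frac2n)\Delta_b+R$, where $\Delta_bu=u_{\alpha\bar\alpha}+u_{\bar\alpha\alpha}$. The Webster curvature of $u^{2/n}\theta$ is $u^{-1-2/n}Lu$. We recall that $\Y(\Sigma)>0$ if and only if the lowest eigenvalue of $L$ is positive \cite{JL1}. This is the case if $R\geq0$ and $R\not\equiv0$.

We keep the assumptions of Section 5, and write $\Sigma^*=\Sigma\setminus\{q\}$. The inequality in Theorem C is a special case of the next result.

\begin{theorem}\label{pmt}
Let $\hat\theta$ be a contact form on $\Sigma^*$ with nonnegative Webster curvature. Suppose that $\hat\theta=u^{2/n}\theta_0$ on the end, where $u=1+\m\rho^{-2n}+o(\rho^{-2n})$ as $\rho\to\infty$. Then $\m\geq0$.
\end{theorem}

\begin{proof}
Suppose that $\m<0$. Choose $\rho_1>\rho_0$ and $\delta>0$ such that $u<1-2\delta$ on $\{\rho=\rho_1\}$. Let $\lambda$ be a smooth nondecreasing function with $\lambda(s)=s$ for $s\leq1-2\delta$, with $\lambda''<0$ on $(1-2\delta,1-\delta)$, and constant for $s\geq1-\delta$. Replace $u$ by $\lambda(u)$ on $\{\rho\geq\rho_1\}$. There $\Delta_bu\leq0$, so
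\[
\Delta_b\lambda(u)=\lambda'(u)\Delta_bu+2\lambda''(u)\,u_\alpha u_{\bar\alpha}\leq0.
\]
The inequality is strict somewhere. Otherwise $u$ would be locally constant on $\{1-2\delta<u<1-\delta\}$, which is impossible because the end is connected and $u\to1$.

The new contact form has $R\geq0$ and $R\not\equiv0$, and it is a constant multiple of $\theta_0$ outside a compact set. After a dilation we may assume that this holds on $\{\rho>\epsilon\}$, with $\rho_0<\epsilon<\epsilon_n$. The form then extends to $\Sigma_\epsilon$ by the same multiple of $\theta_0$. Thus $\Y(\Sigma_\epsilon)>0$, contrary to Proposition \ref{nil}.
\end{proof}

Assume from now on that $\Y(\Sigma)>0$. Fix a contact form $\theta$ on $\Sigma$ that equals $\theta_0$ in the chart centered at $q$. On $\mathbb H^n$ we have $L\rho^{-2n}=c_n\delta_0$ with $c_n>0$ \cite{F}. The solution of $LG=c_n\delta_q$ is positive, and $G-\rho^{-2n}$ is smooth near $q$ by hypoellipticity. Its value at $q$ is the mass $\m$.

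The form $\hat\theta=G^{2/n}\theta$ on $\Sigma^*$ has zero Webster curvature. In the inverted coordinates on the end,
\begin{equation}\label{end}
\hat\theta=u^{2/n}\theta_0,\qquad u=1+\m\rho^{-2n}+O(\rho^{-2n-1}),
\end{equation}
and the horizontal derivatives of $u$ of order $k\geq1$ are $O(\rho^{-2n-k})$. Theorem \ref{pmt} gives $\m\geq0$.

To study equality we push the boundary into the filling. Variation formulas of this kind are known; see \cite{CL,ACMY}. Below, $T$, $A$, $d\hat\mu$ and all covariant derivatives refer to $\hat\theta$.

\begin{lemma}\label{var}
Let $f\geq0$ be smooth with compact support in $\Sigma^*$. There is a deformation of the CR structure of $\Sigma$, defined for small $s\geq0$ and trivial near $q$, through structures with Stein fillings and positive Yamabe constant, whose masses satisfy
\[
c_n(\m_s-\m)=-2ns\int_{\Sigma^*}\big(f|A|^2+\Ima(f_{\alpha\beta}A_{\bar\alpha\bar\beta})\big)\,d\hat\mu+O(s^2).
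\]
\end{lemma}

\begin{proof}
Let $V=fT+if_{\bar\alpha}Z_\alpha-if_\alpha Z_{\bar\alpha}$ be the contact vector field with Hamiltonian $f$. The field $JT$ points into $X$, so $JV$ nowhere points outward. Extend $JV$ to a field supported near $\operatorname{supp}f$, with flow $F_s$. For small $s\geq0$, the space $F_s(X)\subset X$ is a Stein filling of $F_s(\Sigma)$. Pull the CR structure of $F_s(\Sigma)$ back to $\Sigma$.

A $(1,0)$-field $Z(s)$ of this structure annihilates $\bar z^k\circ F_s$, for any holomorphic coordinates $z^k$. Differentiating at $s=0$ gives $\dot Z\bar z^k=iZ(V\bar z^k)=i[Z,V]\bar z^k$. Hence, modulo $T^{1,0}\Sigma$,
\[
\dot Z_\alpha\equiv-i[V,Z_\alpha]\equiv e_{\alpha\beta}Z_{\bar\beta},\qquad e_{\alpha\beta}=f_{\alpha\beta}+ifA_{\alpha\beta}.
\]
In particular the contact distribution is constant to first order. By Gray's theorem, an isotopy that is trivial near $q$ and has zero initial velocity makes it constant. So $\theta$ and $\hat\theta$ are contact forms for all the deformed structures, and the first variation is unchanged.

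Let $\hat R_s$ be the Webster curvature of $\hat\theta$ for the deformed structure. It is $O(s)$ and is supported in a fixed compact subset of $\Sigma^*$. Choose unitary frames with $\dot Z_\alpha=e_{\alpha\beta}Z_{\bar\beta}$. Then $\dot\eta$ is a globally defined form with compact support. By (\ref{str}), $\eta(T)=i\theta^\alpha([T,Z_\alpha])$, and therefore
\[
\dot\eta(T)=i\big(\overline{e_{\alpha\beta}}A_{\alpha\beta}-e_{\alpha\beta}A_{\bar\alpha\bar\beta}\big)=2\Ima(e_{\alpha\beta}A_{\bar\alpha\bar\beta}).
\]
By (\ref{R}) and Stokes' theorem,
\begin{equation}\label{dR}
\frac d{ds}\Big|_{s=0}\int\hat R_s\,d\hat\mu=n\int\dot\eta(T)\,d\hat\mu=2n\int\Ima(e_{\alpha\beta}A_{\bar\alpha\bar\beta})\,d\hat\mu.
\end{equation}

Let $L_s$ be the Yamabe operator of $\theta$ for the deformed structure. For small $s$ its lowest eigenvalue is bounded below by a positive constant. Let $G_s$ be its Green function. Then $G_s-G$ is smooth and
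\[
L_s(G_s-G)=-\hat R_s\,G^{1+2/n}.
\]
It follows that $\|G_s-G\|_{L^2}=O(s)$. Integrating the equation against $G_s$ gives
\[
c_n(\m_s-\m)=-\int\frac{G_s}G\,\hat R_s\,d\hat\mu=-\int\hat R_s\,d\hat\mu+O(s^2).
\]
Now use (\ref{dR}).
\end{proof}

\begin{proof}[Proof of Theorem C]
We have shown that $\m\geq0$. On the sphere every CR chart extends to a Cayley transform \cite{CM}, so the mass is zero.

Conversely, suppose that $\m=0$. Since $\m_s\geq0$, Lemma \ref{var} gives
\[
\int f|A|^2\,d\hat\mu\leq\int|f_{\alpha\beta}A_{\bar\alpha\bar\beta}|\,d\hat\mu
\]
for every $f\geq0$ with compact support. Take $f=\zeta(\rho/\ell)$ on the end and $f=1$ elsewhere, where $\zeta\geq0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The integrand on the right is supported in $\{\ell\leq\rho\leq2\ell\}$, which has volume $O(\ell^{2n+2})$. By (\ref{end}) and the transformation laws for the connection and the torsion \cite{Le}, we have $f_{\alpha\beta}=O(\ell^{-2})$ and $A=O(\ell^{-2n-2})$ there. Letting $\ell\to\infty$ gives $A=0$.

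Thus $T$ is an infinitesimal CR automorphism of $\Sigma^*$. On a connected open subset of $\mathbb H^n$, such a field is the restriction of an element of $\mathfrak{su}(n+1,1)$ \cite{CM}, and its Hamiltonian with respect to $\theta_0$ is a polynomial. On the end this Hamiltonian is $\theta_0(T)=u^{-2/n}$, which tends to $1$. So $u\equiv1$, and $T$ generates the real translations of $w$.

In the chart centered at $q$, the field $T$ is therefore a constant multiple of the real part of $w(z^\alpha\partial_{z^\alpha}+w\partial_w)$. Hence it extends to a nonzero CR vector field on $\Sigma$ that vanishes to second order at $q$. Such a field cannot be Killing for any Riemannian metric, so the CR automorphism group of $\Sigma$ is not compact. By Schoen's theorem \cite{S2}, the only closed strictly pseudoconvex CR manifold with noncompact automorphism group is the sphere.
\end{proof}

\begin{proof}[Proof of Theorem D]
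Suppose that $\Sigma$ is not CR equivalent to the sphere. If $\Y(\Sigma)\leq0$ there is nothing to prove, and if $\Sigma$ is not spherical the strict inequality is the main theorem of \cite{JL3}. In the remaining case, fix any point $q$. Theorem C gives $\m>0$, and we use a test function of the type introduced in \cite{S1}.

Put $p=2+2/n$, so that $\Y(\Sigma)=\inf_\psi\int\psi L\psi\,d\mu/\|\psi\|_p^2$. On $\mathbb H^n$ let
\[
U_\epsilon=\epsilon^n|w+i\epsilon^2|^{-n},\qquad I=\int U_1^p\,d\mu,\qquad I'=\int U_1^{p-1}\,d\mu.
\]
By \cite{JL2}, $LU_\epsilon=\gamma U_\epsilon^{p-1}$ for a constant $\gamma>0$, and $\Y(\mathbb S^{2n+1})=\gamma I^{1-2/p}$. Let $\zeta$ be a fixed cutoff in the chart, equal to $1$ near $q$. The function $h=G-\zeta\rho^{-2n}$ is smooth on $\Sigma$, with $h(q)=\m$. Set
\[
\psi=\zeta U_\epsilon+\epsilon^nh.
\]
Near $q$ we have $Lh=0$. Away from $q$, the function $U_\epsilon-\epsilon^n\rho^{-2n}$ and its derivatives are $O(\epsilon^{n+2})$. Thus $L\psi=\gamma\zeta U_\epsilon^{p-1}+O(\epsilon^{n+2})$ uniformly. Also $\int|\psi|\,d\mu=O(\epsilon^n)$, and the measures $\epsilon^{-n}U_\epsilon^{p-1}d\mu$ converge to $I'\delta_q$. Therefore
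\[
\int\psi L\psi\,d\mu=\gamma\big(I+\m I'\epsilon^{2n}+o(\epsilon^{2n})\big).
\]
By the convexity of $s\mapsto|s|^p$,
\[
\int|\psi|^p\,d\mu\geq\int\big((\zeta U_\epsilon)^p+p\,\epsilon^n(\zeta U_\epsilon)^{p-1}h\big)\,d\mu=I+p\,\m I'\epsilon^{2n}+o(\epsilon^{2n}).
\]
Consequently
\[
\Y(\Sigma)\leq\Y(\mathbb S^{2n+1})\Big(1-\frac{\m I'}I\,\epsilon^{2n}+o(\epsilon^{2n})\Big),
\]
which is less than $\Y(\mathbb S^{2n+1})$ for small $\epsilon$. The infimum is then attained by \cite{JL1}. On the sphere it is attained by the standard contact form \cite{JL2}.
\end{proof}

\end{document}
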